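\documentclass[11pt]{amsart}
\usepackage{amsthm, amsfonts, amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\arr}{\rightarrow}
\newcommand{\larr}{\longrightarrow}
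\newcommand{\SL}{{\rm SL}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\title{Bloch's conjecture on $K_1$ of curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth projective geometrically connected curve over a number field $k$. We prove Bloch's conjecture that the kernel of the norm map $SK_1(C)\arr k^\times$ is a torsion group. It follows that for any smooth affine curve $\Spec A$ over $\overline{\q}$ and any $m\geq 3$, the group $\SL_m(A)$ is generated by elementary matrices.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For an infinite field $F$, the Bloch-Wigner exact sequence
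\[
0\arr {\rm Tor}_1^\z(\mu(F),\mu(F))^\sim \arr K_3^{\rm ind}(F)\arr \PP(F)\arr S_\z^2(F^\times)\arr K_2(F)\arr 0
\]
describes $K$-groups of weight two by means of the scissors congruence group $\PP(F)$ \cite{suslin}. Its left end has a refinement which describes $H_3(\SL_2(F),\z)$. This is due to Hutchinson \cite{hutchinson} up to $2$-torsion, and Mirzaii and Torres P\'erez \cite{mt} made it exact in characteristic $2$. Our subject is the right end. If $F$ is the function field of a smooth projective geometrically connected curve $C$ over a field $k$, the tame symbols and the norms give a complex
\[
\PP(F)\larr S_\z^2(F^\times)\overset{\partial}{\larr} \bigoplus_{x\in C}k(x)^\times \overset{N}{\larr} k^\times .
\]
The cokernel of $\partial$ is $SK_1(C)$, and the homology at the third term is Bloch's group
\[
V(C):=\ker\big(N: SK_1(C)\arr k^\times\big).
\]

For a complex curve of positive genus $V(C)$ has uncountable rank. Bloch \cite{bloch} conjectured that $V(C)$ is torsion when $k$ is a number field. The corresponding question for affine curves is attributed to Vaserstein (see \cite{raskind}). The conjecture is the case $H^3_{\mathcal M}(C,\q(2))$ of the conjectures of Beilinson \cite{beilinson}, and it is one of the simplest instances of the expected vanishing of motivic ${\rm Ext}^2$ over number fields.

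In this paper we prove Bloch's conjecture (Theorem \ref{main}): \emph{for every smooth projective geometrically connected curve $C$ over a number field $k$, the group $V(C)$ is torsion}. Thus $K_1(C)\otimes\q\simeq (k^\times\otimes\q)^2$. We deduce the same statement for $SK_1$ of projective varieties of any dimension, and the vanishing of $SK_1(A)$ for every smooth affine curve $\Spec A$ over $\overline{\q}$ (Corollary \ref{cor}). The proof gives no bound for the order of a class.

Earlier results concern finite coefficients. The quotients $V(C)/m$ were studied by Bloch \cite{bloch} and by Kato and Saito \cite{ks} in the class field theory of arithmetic surfaces. The closest result is Raskind's theorem that $V(C)\otimes \q/\z=0$ \cite{raskind}. For recent work on divisibility and torsion in higher Chow groups see \cite{hs}. Finite coefficients do not detect a uniquely divisible subgroup, and as far as we know the conjecture was open for every curve of positive genus.

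We show that a real valued function which satisfies Weil reciprocity is trivial. After a geometric reduction to units, we apply reciprocity to pairs of horizontal divisors on an arithmetic surface which meet only at points of small norm. Such pairs give many more equations than unknowns. We prove that they are equidistributed, and then a second moment argument shows that the equations have only the obvious solutions.

Several ideas are borrowed. Relations coming from smooth values are the basis of the number field sieve \cite{nfs}. Garland proved vanishing with real coefficients by positivity, both for $K_2$ of number fields \cite{garland1} and for complexes with expanding links \cite{garland2}. The proof of Proposition \ref{reduction} follows Moret-Bailly's construction of integral points \cite{mb}. Lemma \ref{hecke} is a large sieve argument in the style of Duke and Kowalski \cite{dk}. The modulus $W$ is the device of Green and Tao \cite{gt}, and the first two steps of Proposition \ref{rigid} are a form of self-correction \cite{blr}.

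{\bf Notations.} Curves are smooth, projective and geometrically connected, unless they are called affine. The class of $z\in k(x)^\times$ in $SK_1(C)$ is denoted by $\{x,z\}$, and $SK_1(C)$ is written additively. If $D=\sum n_x x$ is a divisor and $z$ is a function invertible along $D$, we put $\{D,z\}:=\sum n_x\{x,z(x)\}$ and $z(D):=N\{D,z\}$. For a measure $\mu$ we write $\mu(A)$ for the integral of a function $A$ and $\mu(A\mid v)$ for its conditional mean.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The reduction to units}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{lem}\label{overQ}
Let $C$ be a curve over a number field $k$. Then $V(C)\otimes \q$ is a direct summand of $V(C_0)\otimes\q$ for some curve $C_0$ over $\q$ with a rational point.
\end{lem}
\begin{proof}
Regard $C$ as a scheme over $\q$. Correspondences act on $SK_1(C)=CH^2(C,1)$. In the decomposition of the Chow motive of $C$, the summand $h^0$ contributes $0$ and $h^2$ contributes $k^\times\otimes\q$, so $h^1$ contributes $V(C)\otimes\q$. The morphisms between the motives $h^1$ are the homomorphisms, up to isogeny, between the Picard varieties \cite[\S3]{scholl}. By Bertini's theorem, a nonzero abelian variety over $\q$ is generated by a curve $C_0$ through its origin, so it is an isogeny factor of the Jacobian of $C_0$. Apply this to $\Pic^0_{C/\q}$.
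\end{proof}

A map to $\pp^1$ is {\it simply branched} if each geometric fibre has at most one ramification point, and this has index $2$. In characteristic zero the geometric monodromy group of such a map of degree $n$ is the symmetric group $\Sigma_n$.

\begin{prp}\label{reduction}
Let $C_0$ be a curve over $\q$ with a rational point and let $\xi\in V(C_0)$. Then there are a finite map of curves $C\arr C_0$, points $b_0,b_\infty\in C(\q)$ and functions $\eps$, $s$ on $C$ such that
\par {\rm (1)} $\dv\eps$ is a nonzero multiple of $b_0-b_\infty$,
\par {\rm (2)} $s$ is simply branched of degree $n\geq 5$, its polar divisor $P_\infty$ is reduced, and $s(b_0)$, $s(b_\infty)$ are distinct nonzero integers,
\par {\rm (3)} the values of $\eps$ on $P_\infty$ are algebraic units, and the image of $\{P_\infty,\eps\}$ in $SK_1(C_0)$ is a positive multiple of $\xi$ modulo torsion.
\end{prp}
\begin{proof}
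Let $c\in C_0(\q)$ and write $\xi=\sum\{x_i,z_i\}$ with distinct $x_i$. By moving $c$ in its linear equivalence class we may assume that $x_i\neq c$. Modulo torsion we may assume that $z_i\neq \pm1$. Choose a nonconstant function $h$, regular outside $c$, with $h(x_i)=z_i+z_i^{-1}$, and let $C$ be the double cover $\eps+\eps^{-1}=h$. The point $c$ splits into two rational points $b_0$, $b_\infty$, and (1) holds. The cover is geometrically connected, since each component contains a zero and a pole of $\eps$. Let $Z'$ be the sum of the points $(x_i,z_i)$ of $C$ and put
\[
Z:=2\big((\deg \eps) Z'-(\deg Z')\,\eps^{*}(1)\big).
\]
Then $\deg Z=0$, $\eps(Z)=1$, and $\{Z,\eps\}$ maps to a positive multiple of $\xi$ modulo torsion.

Consider divisors prime to $b_0+b_\infty$, modulo the divisors of functions with value $1$ at both points. The element $\{D,\eps\}$ depends only on the class of $D$. The classes of degree zero form the generalized Jacobian, an extension of the Jacobian by $\mathbb{G}_m$. The map $D\mapsto \eps(D)$ is a character of it which is nontrivial on $\mathbb{G}_m$, so its kernel is proper. Hence for each prime $p$ the class of $Z$ lies in a compact group of $\q_p$-points.

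Let $Z_0$ be the divisor of zeros of $\eps^M-1$, with $M$ large, and let $n$ be its degree. Then $\{Z_0,\eps\}$ is torsion. For $m\geq 1$ the effective divisors in the class of $Z_0+mZ$ form the affine space
\[
\mathbb{A}_m=\{h\in H^0(C,\OO(Z_0+mZ)): h(b_0)=h(b_\infty)=1\}.
\]
Choose a finite set $S$ of primes outside of which $C$ has good reduction, $\eps$ has no vertical zeros or poles, and $b_0$, $b_\infty$ stay distinct from each other and from the supports of $Z$ and $Z_0$. For $p\notin S$, Riemann-Roch on the fibre shows that $\mathbb{A}_m$ extends to an affine space over $\z_p$. On each divisor in $\mathbb{A}_m(\z_p)$ the function $\eps$ is a $p$-adic unit. For $p\in S$, the effective divisors of degree $n$ on which $\eps$ is a $p$-adic unit form a neighbourhood of $Z_0$. The map from effective divisors to classes is smooth, so it is open on $\q_p$-points. Choose $m$ so that the class of $mZ$ is close to zero at all $p\in S$. Then these neighbourhoods meet $\mathbb{A}_m(\q_p)$.

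By strong approximation, the divisors on which $\eps$ is an algebraic unit are Zariski dense in $\mathbb{A}_m$. A general pencil in $|Z_0+mZ|$ is simply branched, and it meets the hyperplane defined by $\mathbb{A}_m$ in a general point. So we can choose a pencil whose member $P_\infty$ is such a divisor and a coordinate $s$ on it which, after scaling, satisfies (2).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The two families of divisors}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

From now on $C$, $\eps$, $s$ are as in Proposition \ref{reduction}. Write $s=S_0/S_1$ and let $\CC$ be the normalization of $\pp^1_\z={\rm Proj}\,\z[S_0,S_1]$ in $\q(C)$. It is finite and flat of degree $n$ over $\pp^1_\z$. Let $E$ be the closure of $\{b_0,b_\infty\}$, let $\II$ be its ideal sheaf and put $\Lambda_j:=H^0(\CC,\II(j))$. Note that $S_1$ has no zero on $E$. Fix $d\geq 3$ so large that $H^1(\CC,\II(j))=0$ for $j\geq d-2$ and $dn>2\,{\rm genus}(C)+4$. Fix $N_0$ such that, over $\z[1/N_0]$, the fibres of $\CC$ are curves on which $s$ is simply branched, $s(b_0)-s(b_\infty)$ is invertible, and $\dv \eps$ is supported on $E$.

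We denote by $P_f$ the zero scheme of a linear form $f=a_1S_0-a_0S_1$ and by $P_g$ that of a section $g$ of $\OO(d)$. If $a_0,a_1$ are coprime integers, then $P_f=\Spec R_f$ with $R_f$ free of rank $n$ over $\z$. We put $K_f:=R_f\otimes\q$ and $I_f:=\II R_f$. The trivialization $(S_0,S_1)=(a_0,a_1)$ turns $g|_{P_f}$ into an element $g[f]\in R_f$. By the choice of $d$, the restriction $\Lambda_{d-1}\arr I_f$ is surjective. Put
\[
\Delta(f):={\rm disc}(R_f)\,(a_1s(b_0)-a_0)(a_1s(b_\infty)-a_0).
\]
This is a binary form in $a_0,a_1$. If $\Delta(f)\neq0$, then $\Delta(f)\OO_{K_f}\subseteq I_f$.

We first consider real forms $\alpha=a_1S_0-a_0S_1$ and real sections $\gamma$ of $\OO(d)$. For $x\in C(\C)$ write $\alpha(x)$ and $\gamma(x)$ for the values of $\alpha/S_1$ and $\gamma/S_1^d$. Since the norm of $\gamma$ to $\pp^1$ is a binary form, we have
\begin{equation}\label{ell}
\ell(\alpha,\gamma):=\sum_{x\in P_\alpha(\C)}\log|a_1^d\gamma(x)|=\sum_{\beta\in P_\gamma(\C)}\log|\alpha(\beta)|+(\text{a function of }\gamma).
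\end{equation}
Choose small open balls $\cA\subseteq\R^2$ and $\GG\subseteq \Lambda_d\otimes\R$ on whose closures the following hold: $a_1>0$; $P_\alpha$ is reduced and disjoint from $P_\gamma$; $s$ takes $dn$ distinct finite values on $P_\gamma$; and $|\ell|<1$. All conditions but the last hold generically, and the last is obtained by scaling $\gamma$. Let $\EE_\alpha$ and $\EE_\gamma$ be the spaces of functions
\[
\gamma\mapsto \sum_{x\in P_\alpha(\C)}X_x\log|\gamma(x)|\ \ \text{with } \sum_x X_x=0, \qquad\text{and}\qquad
\alpha\mapsto c+\sum_{\beta\in P_\gamma(\C)}Y_\beta\log|\alpha(\beta)|,
\]
respectively, with real coefficients invariant under complex conjugation. The coefficients of such a function $\Psi$ are unique, and $\|\Psi\|$ denotes their maximal absolute value. By compactness, this norm is uniformly equivalent to the $L^2$ norm and to the supremum norm. All this remains true for real sections $\gamma$ of $\OO(d)$ close to $\GG$.

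\begin{lem}\label{arch}
Let $\Psi_\alpha\in\EE_\alpha$ and $\Psi_\gamma\in\EE_\gamma$ be given for all $\alpha\in\cA$ and $\gamma\in\GG$. If $\Psi_\alpha(\gamma)=\Psi_\gamma(\alpha)$ for all $\alpha$ and $\gamma$, then every $\Psi_\alpha$ is zero.
\end{lem}
\begin{proof}
Let $\beta_1,\dots,\beta_{dn}$ be the zeros of $\gamma$, with $\beta_1\neq b_0,b_\infty$. Choose branches of $\log(\pm\alpha(\beta_i))$ and $\log(\pm\gamma(x))$ which are real at real points and conjugate at conjugate points. For fixed $\gamma$ the functions $1$ and $\log(\pm\alpha(\beta_i))$ of $\alpha$ are linearly independent. So, given $\alpha_0$, there are $\alpha_1,\dots,\alpha_{dn+1}\in \cA$ such that all the $P_{\alpha_j}$ are disjoint and the matrix with rows
\[
\Big(1,\ \log(\pm\alpha_j(\beta_1)),\ \dots,\ \log(\pm\alpha_j(\beta_{dn})),\ \Psi_{\alpha_j}(\gamma)\Big),\qquad 0\leq j\leq dn+1,
\]
has a cofactor at $\Psi_{\alpha_0}(\gamma)$ which is not identically zero. By hypothesis its determinant vanishes on $\GG$.

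We continue this identity analytically on the component containing $\GG$ of the variety of complex $\gamma$ with ordered zeros. This component is finite and surjective over the vector bundle on $C$ formed by the pairs $(\gamma,\beta_1)$. For $x\in P_{\alpha_0}$ it therefore contains a divisor on which $\beta_1=x$. Along this divisor $\gamma(x)$ and $\alpha_0(\beta_1)$ vanish simply, and the other arguments of our logarithms are generically invertible. Go around this divisor, and then backwards around the one for another point $x'\in P_{\alpha_0}$. The only entry which changes is $\Psi_{\alpha_0}(\gamma)$, and it changes by $2\pi i(X_x-X_{x'})$. Hence all $X_x$ are equal, and their sum is zero.
\end{proof}

Now let $H\arr\infty$ and put
\[
L:=\log H,\qquad y:=H^{1/100},\qquad W:=w!,
\]
where $w$ is the largest integer with $w!\leq L$. Let $u$ be a large fixed integer, and define $G$ by $(GH^d)^n=y^ue^{u/2}$. Thus $G$ exceeds any prescribed power of $H$ if $u$ is large. Fix a smooth function $\omega\geq0$ on $\Lambda_d\otimes\R$ which is positive exactly on $\GG$. We choose at random
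\begin{itemize}
\item $f\in H\cA$ with $(a_0,a_1)\equiv(0,1) \bmod W$, uniformly,
\item $g\in S_1^d+W\Lambda_d$, with probability proportional to $\omega_g:=\omega((g-S_1^d)/G)$.
\end{itemize}
We put $\alpha:=f/H$ and $\gamma:=g/G$, and call these the {\it real parameters}. The letter $v$ stands for either $f$ or $g$. ``Almost all'' means all outside a set of measure $o(1)$. Note that
\begin{equation}\label{norm}
\log|N(g[f])|=u\log y+u/2+\ell(\alpha,\gamma).
\end{equation}

\begin{lem}\label{units}
For large $H$ and every $g$, the values of $\eps$ on $P_g$ are algebraic units and $\{P_g,\eps\}=d\{P_\infty,\eps\}$.
\end{lem}
\begin{proof}
Since $g=S_1^d$ on $E$, the scheme $P_g$ does not meet $E$. So $\eps$ is a unit at the primes not dividing $N_0$. If $p\mid N_0$, then $g$ tends $p$-adically to $S_1^d$. So the points of $P_g$ tend to those of $P_\infty$, near which $\eps$ is a unit. The formula holds because $g/S_1^d$ has the value $1$ at $b_0$ and $b_\infty$.
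\end{proof}

For a prime $y\leq p\leq ey$, call a fibre of $\CC$ over a point of $\pp^1(\F_p)$ {\it split} if it consists of $n$ distinct $\F_p$-points, none on $E$. Its points are the {\it split points}. For such a point $x$ put
\[
t(x):=\log(p/y)\in[0,1],\qquad \lambda(x):=(n-1)!\,\frac{\log p}{p}.
\]
We write $p_i$, $t_i$ for the quantities attached to $x_i$. Let $\lambda_v$ be the measure $\lambda$ on the split points of $P_v$. Let $\nu$ be the measure which gives the weight
\[
\Pr(f)\Pr(g)\,p_1\lambda(x_1)\,p_2\lambda(x_2)
\]
to each $(f,g,x_1,x_2)$ such that $x_1,x_2$ are split points of $P_f\cap P_g$ and $p_1\neq p_2$.

\begin{lem}\label{nu}
{\rm (i)} The mass of $\nu$ is $1+o(1)$. Up to $o(1)$ in total variation, $x_1$ and $x_2$ are independent. Given $(x_1,x_2)$, the elements $f$ and $g$ are independent, and their real parameters have asymptotically their unconditional distributions.
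\par {\rm (ii)} For almost all $v$, the image of $\lambda_v$ under $t$ tends weakly to the Lebesgue measure on $[0,1]$, and the distribution of $(x_1,x_2)$ given $v$ is $\lambda_v\otimes\lambda_v$ up to $o(1)$.
\par {\rm (iii)} If $|A|\leq 1$ depends only on $(v,x_1)$, then $\nu(A\mid x_1,x_2)=\nu(A\mid x_1)+o(1)$ in $L^2(\nu)$. If $A$ depends only on $v$, then $\nu(A\mid x_1,x_2)=\nu(A)+o(1)$ in $L^2(\nu)$. Both estimates are uniform in $A$.
\end{lem}
\begin{proof}
By the Weil bound for the Galois closure of $s$, there are $p/n!+O(\sqrt p)$ split fibres over $p$. There are $O(y^2)$ events of the form ``$f$ vanishes on a given split fibre'' or ``$g$ vanishes at a given split point''. Each is one linear congruence modulo $p$. Any two of them are independent, also after imposing such congruences at other primes. A count of lattice points gives these probabilities with relative error $O(H^{-1/2})$, jointly with the real parameter. Now (i) follows from the prime number theorem and (ii) from Chebyshev's inequality.

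For (iii) fix $x_1$ and let $\mathbb{E}$ be the mean over those $v$ for which $x_1\in P_v$. Bessel's inequality for these almost orthogonal events gives
\[
\sum_{x_2}\frac1{p_2}\big|\mathbb{E}(A\mid x_2\in P_v)-\mathbb{E}(A)\big|^2\ll1 .
\]
The probability of $x_2$ is $O(L/(yp_2))$, so the first estimate follows. The second follows by repeating the argument for $x_1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The character sums}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By Cohen's quantitative form of the Hilbert irreducibility theorem \cite{cohen}, for all but $O(H^{3/2}L)$ forms $f$ the algebra $K_f$ is a field whose Galois closure $\widetilde K_f$ has the group $\Sigma_n$. Likewise $\widetilde K_f\widetilde K_{f'}$ has the group $\Sigma_n\times\Sigma_n$ for all but $O(H^{7/2}L)$ pairs $(f,f')$. We consider only primitive $f$ with the group $\Sigma_n$. These are almost all $f$.

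The split points of $P_f$ are primes of $K_f$. For a unitary Hecke character $\chi$ of $K_f$ put
\[
S_f(\chi):=\sum_x\lambda_f(x)\chi(x)\ll 1,
\]
with $\chi(x)=0$ if $\chi$ is ramified at $x$. We call $\chi$ a {\it base change} if it factors through the norm to the ideles of $\q$. In this case $\chi(x)=\psi(p)p^{-i\theta}$ for a primitive Dirichlet character $\psi$ and a real $\theta$, and we write $S_f(\psi,\theta)$ for the sum.

\begin{lem}\label{basechange}
Suppose that $\widetilde K_f\widetilde K_{f'}$ has the group $\Sigma_n\times\Sigma_n$. If Hecke characters $\chi$ of $K_f$ and $\chi'$ of $K_{f'}$ have the same pullback to $\widetilde K_f\widetilde K_{f'}$, then $\chi$ is a base change.
\end{lem}
\begin{proof}
We regard Hecke characters as characters of Weil groups. Let $M$, $M'$ be the Weil groups of $\widetilde K_f$, $\widetilde K_{f'}$. They are normal in $W_\q=MM'$. The restriction of $\chi$ to $M\cap M'$ is invariant under conjugation by $M$, and also by $M'$ because it agrees with $\chi'$. Hence $(a,b)\mapsto\chi([a,b])$ is a bimultiplicative pairing on $M\times M'$. It is trivial for $b\in M'\cap W_{K_f}$. The image of this subgroup in $M'/(M\cap M')=\Sigma_n$ is $\Sigma_{n-1}$, which maps onto the abelianization. So the pairing is trivial, and $ab\mapsto\chi(a)\chi'(b)$ is a character of $W_\q$. On $W_{K_f}$ it differs from $\chi$ by a character of $W_{K_f}/M=\Sigma_{n-1}$, and this extends to $\Sigma_n$.
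\end{proof}

\begin{lem}\label{hecke}
For every $B$ there is $\eta>0$ with the following property. For almost all $f$, we have $|S_f(\chi)|\leq H^{-\eta}$ for every $\chi$ of analytic conductor at most $H^B$ which is not a base change.
\end{lem}
\begin{proof}
Let $k$ be large in terms of $B$ and $\CC$, and put $\eta=1/(200k)$ and $M=y^k$. Suppose that the bound fails for $H^{19/10}$ forms. By Cohen's bound and Tur\'an's theorem, it fails for some $(f_j,\chi_j)$, $1\leq j\leq R$, with $R\geq H^{1/4}$ and with pairwise linearly disjoint Galois closures.

Let $b_j$ be the multiplicative function, supported on squarefree integers, such that $b_j(p)$ is the sum of the pullback of $\chi_j$ over the primes of $\widetilde K_{f_j}$ of norm $p$. At the primes which divide $\Delta(f_j)$ or the norm of the conductor we put $b_j(p)=0$. Let $c(m)=k!\prod_{p\mid m}(\log p)/p$ if $m$ is a product of $k$ distinct primes in $[y,ey]$, and $c(m)=0$ otherwise. Then
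\[
\sum_m c(m)b_j(m)=S_{f_j}(\chi_j)^k+O(y^{-1+o(1)}),\qquad \sum_m c(m)^2\leq M^{-1}H^{o(1)}.
\]
Take a smooth $h\geq 0$ with compact support in $(0,\infty)$ and $h=1$ on $[1,e^k]$. Put $G_{ij}=\sum_m b_i(m)\overline{b_j(m)}h(m/M)$. Clearly $G_{jj}\leq MH^{o(1)}$.

For $i\neq j$, the series $\sum b_i(m)\overline{b_j(m)}m^{-z}$ is the product of a Hecke $L$-function of $\widetilde K_{f_i}\widetilde K_{f_j}$ and an Euler product which is holomorphic and of size at most $H^{o(1)}$ for ${\rm Re}\,z\geq 3/4$. By Lemma \ref{basechange} its character is not a power of the norm, so the $L$-function is entire. Its analytic conductor is $H^{O(1)}$, with an exponent independent of $k$. Mellin inversion and the convexity bound \cite[Chapter 5]{ik} give $G_{ij}\ll M^{3/4}H^{O(1)}\leq M^{7/8}$. By Bessel's inequality for almost orthogonal vectors,
\[
RH^{-2k\eta}\ll \Big(\sum_m c(m)^2\Big)\max_i\sum_j|G_{ij}|\leq H^{o(1)}\big(1+RM^{-1/8}\big).
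\]
This is impossible for large $k$.
\end{proof}

\begin{lem}\label{dirichlet}
{\rm (i)} We have $\sum_\psi|S_f(\psi,\theta)|^{1200}\ll L^{600}$, where $\psi$ runs over the primitive characters of conductor at most $H^3$.
\par {\rm (ii)} For every $J_1$ there is $J_2$ with the following property. For almost all $f$ there is a set $\NN_f$ of at most $L^{J_2}$ integers in $(L^{J_1+J_2},H^3]$ such that, if the conductor of $\psi$ is at most $H^3$ and is not in $\NN_f$, and if $|\theta|\leq L^{J_1}$, then
\[
S_f(\psi,\theta)=1_{\psi=1}\int_0^1(ye^t)^{-i\theta}dt+O(L^{-J_1}).
\]
\end{lem}
\begin{proof}
Part (i) is the multiplicative large sieve inequality \cite[Chapter 7]{ik} for $S_f(\psi,\theta)^{600}$, since $y^{600}=H^6$.

In (ii) it is enough to let $\theta$ run over a grid of mesh $L^{-J_1-1}$. By (i), at most $L^{J_2}$ characters have $|S_f(\psi,\theta)|>L^{-J_1}$ at some point of the grid, for a suitable $J_2$. Let $\NN_f$ consist of those of their conductors which exceed $L^{J_1+J_2}$. There remain $L^{O(1)}$ pairs $(\psi,\theta)$ of smaller conductor. For each of them, the independence used in Lemma \ref{nu} shows that
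\[
S_f(\psi,\theta)-\sum_{y\leq p\leq ey}\psi(p)p^{-1-i\theta}\log p
\]
has mean square at most $y^{-1+o(1)}$. So for almost all $f$ all these differences are at most $y^{-1/4}$. Now apply the Siegel-Walfisz theorem and partial summation.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The intersections with small points}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The constants are chosen in the following order. First $B$ is large in terms of $\CC$ and $d$, and $\eta$ is given by Lemma \ref{hecke}. Then $u$ is large in terms of these, and $J:=n+u+1$. Finally $J_1$ is large in terms of $J$. We call $f$ {\it good} if it satisfies the conclusions of Lemmas \ref{hecke} and \ref{dirichlet} and if the sum of $1/p$ over the primes $p>w$ dividing $\Delta(f)$ is at most $w^{-1/2}$. This sum has mean $O(1/w)$, so almost all $f$ are good. For good $f$ put
\[
\kappa_f:=\Res_{z=1}\zeta_{K_f}(z)\prod_{\fp\mid W}(1-N\fp^{-1})\ll L^{n}.
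\]

Let $\varrho_j$ be the density of the sum of $j$ independent uniform variables on $[0,1]$. Consider the tuples $(f,g,x_1,\dots,x_u)$ in which $f$ is good, the $x_i$ are split points of $P_f$, and
\begin{equation}\label{smooth}
g[f]\,\OO_{K_f}=x_1\cdots x_u .
\end{equation}
By (\ref{norm}) they satisfy $\sum t_i=u/2+\ell$. Let $\mu$ be the measure which gives such a tuple the weight
\[
\Pr(f)\Pr(g)\,\frac{\kappa_f}{\varrho_u(u/2+\ell)}\prod_{i=1}^up_i\lambda(x_i).
\]
It is symmetric in the $x_i$. The probability that $g[f]$ is divisible by a product of two split points over the same prime is $O(1/y)$. So the tuples with $p_i=p_j$ for some $i\neq j$ have mass $O(L^J/y)$.

Fix $x_1,x_2$ with $p_1\neq p_2$, and consider only those $f$ and $g$ which vanish at both points. Put
\[
r_f(g):=\kappa_f\sum_{x_3,\dots,x_u}\ \prod_{i=3}^u p_i\lambda(x_i),\qquad
r^0_f(g):=\varrho_{u-2}(u/2+\ell-t_1-t_2),
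\]
where the sum is over the solutions of (\ref{smooth}). Both depend only on $g[f]$, and $r_f\leq L^J$. For two such forms $f$, $f'$ let $q:=f'[f]\in\z$ be their determinant. It is a multiple of $p_1p_2$ and $q\ll H^2$. We call $(f,f')$ a {\it good pair} if $f$ and $f'$ are good,
\[
|q|\geq H^2L^{-3J},\qquad p_1^2\nmid q,\qquad p_2^2\nmid q,
\]
and no element of $\NN_f\cup\NN_{f'}$ divides $qW^2$. Let $\sigma$ be the sum of $1/p$ over the primes $p>w$ which divide $q\Delta(f)\Delta(f')$. We call $g$ {\it admissible} if its only zeros on $P_f\cap P_{f'}$ are $x_1$ and $x_2$.

\begin{lem}\label{coset}
Let $(f,f')$ be a good pair and let $\Gamma$ be a coset of $Wf'\Lambda_{d-1}$ consisting of admissible $g$. Then
\[
\sum_{g\in\Gamma}\omega_g\,r_f(g)=e^{O(\sigma)}\sum_{g\in\Gamma}\omega_g\,r^0_f(g)+O(L^{-2J}|\Gamma|),
\]
where $|\Gamma|$ is the number of $g\in\Gamma$ with $g/G$ in a fixed large ball.
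\end{lem}
\begin{proof}
Write $K=K_f$. As $g$ runs over $\Gamma$, the element $\xi=g[f]$ runs over a full class $\fc$ modulo $\fj:=qWI_f$. We have $\xi\equiv a_1^d \bmod WI_f$, and $a_1$ is invertible modulo $WI_f$. So $x_1$ and $x_2$ are the only maximal ideals which contain both $\fj$ and $\xi$.

All lattices here are generated by vectors of length $H^{O(1)}$, and $G$ is a large power of $H$. Hence the sum of $\omega_g$ over the $g\in \Gamma$ with a given $\xi$ is a Riemann sum, equal to $N_*(h(\xi/GH^d)+O(H^{-1}))$. Here $N_*$ is a constant and $h$ is a fibre integral of $\omega$. The function $h$ is supported in a fixed compact subset of $(K\otimes\R)^\times$. Its derivatives of order $j$ are $O((H^2/|q|)^j)=O(L^{3Jj})$. Let $|\fc|$ be the number of $\xi\in\fc$ of size $O(GH^d)$. Then $N_*|\fc|\ll L^{3nJ}|\Gamma|$. Writing $h(\xi)$ for $h(\xi/GH^d)$, it is enough to prove
\begin{equation}\label{goal}
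\sum_{\xi\in\fc}h(\xi)r_f=e^{O(\sigma)}\sum_{\xi\in\fc}h(\xi)r_f^0+O\big(L^{-(3n+2)J}|\fc|\big).
\end{equation}

Put $m=qW\Delta(f)$, so that $m\OO_K\subseteq\fj$. If some $x_i$ with $i\geq3$ divides $m$, then it is $x_1$ or $x_2$. This concerns a proportion $O(1/y)$ of the $\xi$, so we may omit these terms. The sums $S_f(\chi)$ then change by $O(L/y)$, which affects none of the estimates below.

Let $\widehat\fc$ be the closure of $\fc$ in $\widehat\OO_K$, and let $\Omega$ be the set of elements of $\widehat\fc$ which generate the ideal $x_1x_2$. It is invariant under the group $U$ of units of $\widehat R_f$ congruent to $1$ modulo $\fj$. On the ideles of $K$ consider $\Phi=(h\cdot|N|/p_1p_2)\otimes 1_\Omega$. Use Tate's measure $d\xi/|N\xi|$ at infinity, and give the volume $1$ to $\widehat\OO_K^\times$ and to $\widehat\OO_K$. Fourier inversion on the idele class group gives
\begin{equation}\label{fourier}
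\sum_{\xi\in\fc}h(\xi)r_f=\frac{\kappa_f}{|D_K|^{1/2}\Res\zeta_K}\int\widehat\Phi(\chi)S_f(\chi)^{u-2}d\chi .
\end{equation}
Here $\chi$ runs over the Hecke characters trivial on $U$, and $d\chi=d\theta/2\pi$ on each line $\chi|\cdot|^{i\theta}$. We compare the multiplicative and additive volumes prime by prime. Above $W$ all elements of $\widehat\fc$ are units, and every other prime $p\mid m$ gives a factor $1+O(1/p)$. Thus
\[
\frac{\kappa_f\vol^\times(\Omega)}{p_1p_2\Res\zeta_K}=e^{O(\sigma)}\vol(\widehat\fc).
\]
Note that $e^{O(\sigma)}\leq L$. So if the archimedean parameters of $\chi$ have size $T$, the coefficient of $S_f(\chi)^{u-2}$ in (\ref{fourier}) is $O_j\big(L|\fc|(1+T/L^{3J})^{-j}\big)$ for every $j$. We distinguish three kinds of characters.

{\it Characters which are not base changes.} The class number, the regulator and the index of $U$ are $H^{O(1)}$. So the characters with parameters at most $T$ have measure $O(H^B(1+T)^n)$. Those with $T>H$ are negligible by the decay. Those with $T\leq H$ have analytic conductor at most $H^B$, and by Lemma \ref{hecke} they contribute $O(L|\fc|H^{B+n-\eta(u-2)})=O(|\fc|/H)$.

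{\it Base changes with $\psi\neq1$.} We claim that the conductor of $\psi$ divides $qW^2$. If $p\nmid N_0$, the fibre of $P_f$ over $p$ has an \'etale point outside $E$, because $n\geq5$. So the norms from $U$ include all $p$-adic units congruent to $1$ modulo $qW$. If $p\mid N_0$, then $U$ contains the scalars congruent to $1$ modulo $qWs(b_0)s(b_\infty)$, and their $n$-th powers include $1+qW^2\z_p$. This proves the claim. In particular the conductor is at most $H^3$ and is not in $\NN_f$. We use Lemma \ref{dirichlet}(i) for $1200$ of the factors $S_f(\chi)$. For one more factor we use Lemma \ref{dirichlet}(ii) if $|\theta|\leq L^{J_1}$, and for larger $\theta$ we use the decay. The contribution is $O(|\fc|L^{601+6J-J_1})$.

{\it The line $\psi=1$.} With the same error we may replace $S_f(1,\theta)$ by $\int_0^1(ye^t)^{-i\theta}dt$. The integral over $\theta$ then produces $\varrho_{u-2}$, and we get
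\[
e^{O(\sigma)}\frac{\vol(\widehat\fc)}{|D_K|^{1/2}}\int h(\xi)r_f^0\,d\xi .
\]
On replacing the integral by a Riemann sum we obtain (\ref{goal}).
\end{proof}

Put $\rho:=\varrho_{u-2}(u/2+\ell-t_1-t_2)/\varrho_u(u/2+\ell)$. This is the density of $(t_1,t_2)$ when $(t_i)$ is uniformly distributed on the slice $\sum t_i=u/2+\ell$ of $[0,1]^u$. It is continuous and lies between two positive constants.

\begin{prp}\label{ind}
Let $h$ be a fixed continuous function of $(\alpha,\gamma,t_1,t_2)$. Uniformly for all functions $A(f,x_1,x_2)$ and $A'(g,x_1,x_2)$ bounded by $1$, we have
\[
\mu(AA'h)=\nu(AA'h\rho)+o(1).
\]
\end{prp}
\begin{proof}
We approximate $h/\varrho_u(u/2+\ell)$ by sums of products and absorb the factors in $A$ and $A'$. We may assume that $A$ is supported on good $f$. Put $D_f=r_f-r_f^0$ for good $f$ and $D_f=0$ otherwise. We must show that $\nu(AA'D_f)=o(1)$. By the Cauchy-Schwarz inequality it is enough to prove
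\begin{equation}\label{cs}
\mathbb{E}_{x_1,x_2}\mathbb{E}_{f,f'}\big|\mathbb{E}_g\,D_f(g)D_{f'}(g)\big|=o(1),
\end{equation}
where $f$, $f'$, $g$ are independent subject to vanishing at $x_1$ and $x_2$.

Fix $x_1$, $x_2$ and a good $f$. For $N$ prime to $p_1p_2$ we have
\begin{equation}\label{divides}
\Pr(N\mid q)\ll W^2/N+H^{-1/3},
\end{equation}
and the factor $W^2$ can be omitted if $N$ is prime to $W$. For $N\leq H^{1/2}$ this is the equidistribution of $f'$ in residue classes. For larger $N$ it holds because each value of $q$ comes from $O(1)$ forms $f'$. The probability that $p_1$ or $p_2$ divides an element of $\NN_f$, or that its square divides $q$, is at most $y^{-1+o(1)}$. With (\ref{divides}) and the size of $\NN_f$, this shows that two good forms fail to be a good pair with probability $O(L^{-3J})$. Such pairs contribute $O(L^{-J})$ to (\ref{cs}).

Let $(f,f')$ be a good pair. A section $g$ which is not admissible vanishes at a further point of $P_f\cap P_{f'}$, over a prime $p>w$ which divides $q$. If $y\leq p\leq ey$, this has probability $O(1/y)$ and is negligible. Otherwise $r_f(g)=r_{f'}(g)=0$, so these $g$ contribute $O(\sigma)$.

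The admissible $g$ form a union of cosets $\Gamma$, and $D_{f'}$ is constant on each of them. By Lemma \ref{coset} they contribute
\[
\ll \sigma e^{O(\sigma)}\,\mathbb{E}_g\big(1_{\rm admissible}|D_{f'}|\big)+L^{-J}.
\]
The same lemma with $f$ and $f'$ exchanged bounds the last mean by $O(e^{O(\sigma)})$. It remains to show that $e^{c\sigma}-1$ has mean $o(1)$ for fixed $c$. The primes dividing $p_1p_2\Delta(f)\Delta(f')$ contribute $o(1)$ to $\sigma$. For the others we expand $\prod_{p\mid q}(1+2c/p)-1$ over the divisors of $q$. By (\ref{divides}) its mean is $O(\sum_{N>w}N^{-3/2}+H^{-1/4})=o(1)$.
\end{proof}

From now on we delete the tuples with a repeated prime and normalize $\mu$ to have mass $1$. Proposition \ref{ind} remains true. Since its test functions are arbitrary, it can be used conditionally: one multiplies by the indicator function of the set where a conditional estimate fails. Together with Lemma \ref{nu} and the bounds on $\rho$, this gives the following.

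\begin{cor}\label{cond}
There is a constant $c_0\geq1$ with the following property. Let $\{v,v'\}=\{f,g\}$, let $\mathsf S$ be a set of pairs $(v,x)$ and let $\mathsf S'$ be a set of pairs $(v',x)$. Then for almost all $(v,x_1)$ and all $j\geq2$, up to errors $o(1)$ which are uniform in the sets,
\par {\rm (i)} $c_0^{-1}\lambda_v(\mathsf S)\leq \mu\big((v,x_j)\in\mathsf S\mid v,x_1\big)\leq c_0\lambda_v(\mathsf S)$,
\par {\rm (ii)} $\mu\big((v',x_j)\in\mathsf S'\mid v,x_1\big)\leq c_0\,\nu\big((v',x_1)\in\mathsf S'\big)$,
\par {\rm (iii)} $\mu\big((v',x_1)\in\mathsf S'\mid v,x_1\big)\geq c_0^{-1}\nu\big((v',x_1)\in\mathsf S'\mid x_1\big)$.
\end{cor}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The reciprocity equation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A function on split points is {\it balanced} if its sum over each split fibre is zero. In this section we study the equation
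\begin{equation}\label{rec}
\sum_{i=1}^uX(f,x_i)+\Psi_f(\gamma)=\sum_{i=1}^uY(g,x_i)+\Psi_g(\alpha)\qquad\text{on the support of }\mu .
\end{equation}
The unknowns are real functions $X$ and $Y$, with each $X(f,\cdot)$ balanced, and elements $\Psi_f\in\EE_\alpha$ and $\Psi_g\in\EE_\gamma$. No bound on them is assumed. We denote the common value by $Z$.

There are two ways to change a solution. First, we may {\it adjust} $g$: we subtract $\kappa_0+\kappa_1t$ from $Y(g,\cdot)$ and add $u\kappa_0+\kappa_1(u/2+\ell)$ to $\Psi_g$. By (\ref{ell}) the latter function lies in $\EE_\gamma$, and $Z$ is unchanged. Second, we may {\it shift}: we subtract the same balanced function of $x$ from $X$ and $Y$. Neither operation changes the differences $Y_\beta-Y_{\beta'}$ of the coefficients of $\Psi_g$.

\begin{lem}\label{var}
There is $c>0$ with the following property. Let $Y(g,x)$ be bounded, and let $r$ be a sum of boundedly many terms $A(f)A'(g)h(\alpha,\gamma)$, with $A$, $A'$ bounded and $h$ fixed and continuous. Then for almost all $g$,
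\[
\mu\Big(\big(\textstyle\sum_i Y(g,x_i)+r\big)^2\ \Big|\ g\Big)\geq c\,\displaystyle\min_{\kappa_0,\kappa_1}\|Y(g,\cdot)-\kappa_0-\kappa_1t\|^2_{L^2(\lambda_g)}-o(1).
\]
\end{lem}
\begin{proof}
Put $\rho_1=\int\rho\,dt_2$. For $U\in L^2[0,1]$ consider the variance of $\sum U(t_i)$ on the slice $\sum t_i=u/2+\ell$. This quadratic form is given by multiplication by $u\rho_1$ plus a compact operator, and it is norm continuous in $\ell\in[-1,1]$. If it vanishes at $U$, then $U(t_1)+U(t_2)$ is almost everywhere a function of $t_1+t_2$, so $U$ is affine. Hence the variance is at least a constant times the square of the distance from $U$ to the affine functions, uniformly in $\ell$.

Now expand the square in the statement. Each term involves at most two of the $x_i$. By Proposition \ref{ind} and Lemma \ref{nu}, we may compute it as if $f$ were independent of $g$ and $(x_1,x_2)$ had the distribution $\rho\,\lambda_g\otimes\lambda_g$. By Lemma \ref{nu}(ii) we can couple a point $x$ of distribution $\lambda_g$ with a uniform variable $t'$ such that $t(x)-t'=o(1)$. Write $Y=U(t')+Y'$, where $Y'$ has mean zero given $t'$. Up to $o(1)$, we get the mean over $f$ of the slice average of $(\sum U(t_i)+r)^2$ plus the mean of $u\rho_1Y'^2$. The claim follows from the first paragraph.
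\end{proof}

In the next lemma $U_v$ denotes $X(f,\cdot)$ or $Y(g,\cdot)$. Adjustments are allowed only if $v=g$.

\begin{lem}\label{local}
There are constants $\delta_1,c_1>0$ with the following property. Fix $0<\delta\leq\delta_1$. For any solution of {\rm (\ref{rec})} and almost all $v$, if $\mu(|Z|>1\mid v)\leq\delta$, then after an adjustment
\[
\|\Psi_v\|\leq c_1,\qquad \lambda_v(|U_v|>c_1)\leq c_1\delta .
\]
The measure of the exceptional set tends to zero uniformly in the solution.
\end{lem}
\begin{proof}
Put $\delta_0=1/(4uc_0)$. Call $T\geq1$ a {\it bound} for $v$ if, after some adjustment, $\sup|\Psi_v|\leq T$ and $\lambda_v(|U_v|>T)\leq\delta_0$. For each $v$ choose a bound $T$, with its adjustment, such that $T\leq2$ or $T/2$ is not a bound.

By Corollary \ref{cond}(i), for almost all $(v,x_1)$ the conditional probability that $|U_v(x_j)|\leq T$ for all $j\geq2$ is at least $1/2$. If this happens and $|U_v(x_1)|>(u+1)T$, then $|Z|>1$. Hence, for almost all $v$ which satisfy the hypothesis,
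\begin{equation}\label{tail}
\lambda_v\big(|U_v|>(u+1)T\big)\ll\delta .
\end{equation}
It remains to show that $T\ll1$.

Define $U'$ by replacing $U_v$ by zero at the points in (\ref{tail}), and, if $v=f$, on the whole fibres which contain them. Then $Z'=\sum U'(x_i)+\Psi_v$ is $O(T)$, and it equals $Z$ with conditional probability $1-O(\delta)$. So $\mu(Z'^2\mid v)\ll1+\delta T^2$. We claim that, after an adjustment,
\[
\|U'\|^2_{L^2(\lambda_v)}+\|\Psi_v\|^2\ll\mu(Z'^2\mid v)+o(T^2).
\]
For $v=g$, Lemma \ref{var} applied to $U'/T$ bounds the first term, and the triangle inequality then bounds the second. For $v=f$ we expand $Z'^2$ and use Proposition \ref{ind} and Lemma \ref{nu}. All mixed terms are $o(T^2)$ because $U'$ is balanced. This proves the claim.

By Chebyshev's inequality and (\ref{tail}), if $\delta_1$ is small, then $v$ has a bound which is $O(1+\sqrt\delta\,T)$. If $\delta_1$ is small enough, the choice of $T$ now forces $T\ll1$.
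\end{proof}

\begin{prp}\label{rigid}
Let a solution of {\rm (\ref{rec})} be given for each $H$. Then for large $H$ there is a $g$ such that all the coefficients $Y_\beta$ of $\Psi_g$ are equal.
\end{prp}
\begin{proof}
Fix a small $\delta>0$. The implied constants below do not depend on $\delta$. Let $\tau$ be the infimum of the numbers $r>0$ such that $\mu(|Z|>r)\leq\delta$ after some shift. We claim that $\tau=0$ for large $H$. If not, we pass to a subsequence, rescale and shift, so that
\[
\tau=1/2,\qquad \mu(|Z|>1)\leq\delta .
\]

{\it Step 1. Bounds at almost all divisors.} By Markov's inequality, $\mu(|Z|>1\mid g)\leq\sqrt\delta$ outside a set of $g$ of measure $\sqrt\delta$. By Lemma \ref{local}, after adjustments, $\Psi_g$ and $Y(g,x_1)$ are $O(1)$ with probability $1-O(\sqrt\delta)$. By Corollary \ref{cond}(ii) and symmetry, for \emph{almost all} $f$ the right side of (\ref{rec}) is $O(1)$ with conditional probability $1-O(\sqrt\delta)$. So Lemma \ref{local}, after scaling, applies to almost all $f$. The same argument with the two sides exchanged then applies to almost all $g$. Thus, after new adjustments, there is a constant $c_2$ such that for almost all $v$
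\[
\|\Psi_v\|\leq c_2,\qquad \lambda_v(|U_v|>c_2)\ll\sqrt\delta .
\]

{\it Step 2. Bounds at almost all points.} By Corollary \ref{cond}(i) and (ii), for almost all $(v,x_1)$ the terms of (\ref{rec}) which do not involve $x_1$ are all $O(1)$ with conditional probability $1-O(\sqrt\delta)$. When this happens,
\begin{equation}\label{diff}
X(f,x_1)-Y(g,x_1)=O(1).
\end{equation}
Let $m(x_1)$ be a median of $Y(g,x_1)$ under $\nu(\,\cdot\mid x_1)$. By Corollary \ref{cond}(iii), for almost all $(f,x_1)$ each of the events $Y(g,x_1)\geq m(x_1)$ and $Y(g,x_1)\leq m(x_1)$ has conditional probability at least $1/(3c_0)$. If $\delta$ is small, each of them occurs together with (\ref{diff}). Hence $X(f,x_1)=m(x_1)+O(1)$ for almost all $(f,x_1)$. Using (\ref{diff}) with $v=g$, we get $Y(g,x_1)=m(x_1)+O(1)$ for almost all $(g,x_1)$.

Since $X$ is balanced, the mean of $m$ over the fibre of $x_1$ is $O(1)$ for almost all $x_1$. Subtract these means from $m$, and shift by the resulting balanced function. Now all terms of (\ref{rec}) are $O(1)$ outside a set of measure $o(1)$. Replace the exceptional values by zero, on whole fibres in the case of $X$. Then all terms are bounded, (\ref{rec}) holds up to $o(1)$ in $L^2(\mu)$, and $Z$ has changed only on a set of measure $o(1)$.

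{\it Step 3. The finite places.} Put $X=0$ for the forms which are not good, and shift by the mean of $X(f,x)$ over the forms $f$ which vanish at $x$. This mean is bounded and balanced. Now $\nu(X(f,x_1)\mid x_1)=o(1)$ in $L^2(\nu)$. Multiply (\ref{rec}) by $X(f,x_1)/\rho_1(\alpha,\gamma,t_1)$, where $\rho_1=\int\rho\,dt_2$, and integrate against $\mu$. We evaluate the terms by Proposition \ref{ind} and Lemma \ref{nu}, approximating continuous factors by sums of products.

In the terms which contain $\Psi_f$, $\Psi_g$ or some $x_j$ with $j\geq2$, we can average $X(f,x_1)$ over the fibre of $x_1$ while $f$ and $t_1$ are fixed. For the terms which contain $g$ this uses Lemma \ref{nu}(iii). As $X$ is balanced, these terms are $o(1)$. In the term with $Y(g,x_1)$, the factor $\rho/\rho_1$ has integral $1$ over $t_2$. So this term is
\[
\nu\big(\nu(X\mid x_1)\,\nu(Y\mid x_1)\big)+o(1)=o(1).
\]
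What remains is $\mu(X(f,x_1)^2/\rho_1)=o(1)$. Thus $X=o(1)$ in $L^2(\mu)$.

{\it Step 4. The infinite places.} Now $\sum Y(g,x_i)+\Psi_g(\alpha)-\Psi_f(\gamma)=o(1)$ in $L^2(\mu)$. By Lemma \ref{var}, after bounded adjustments we have $Y=o(1)$, and therefore
\[
\Psi_f(\gamma)-\Psi_g(\alpha)=o(1)\quad\text{in }L^2(\mu).
\]
The pairs $(\alpha,\Psi_f)$ and $(\gamma,\Psi_g)$ lie in fixed compact sets, and they are asymptotically independent by Proposition \ref{ind} and Lemma \ref{nu}. Along a subsequence their distributions converge. On the product of the supports of the two limits the equality $\Psi(\gamma)=\Psi'(\alpha)$ holds everywhere, by continuity. These supports project onto the closures of $\cA$ and $\GG$. Lemma \ref{arch}, applied to arbitrary selections from them, shows that $\Psi=0$ on the first support. Hence $\Psi_f$ tends to zero in probability.

So after our shifts $Z$ tends to zero in probability. This contradicts $\tau=1/2$, and the claim is proved.

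Finally fix a large $H$ and let $r>0$. Since $\tau=0$, Markov's inequality and Lemma \ref{local} give a $g$ with $\|\Psi_g\|\leq c_1r$ after a shift and an adjustment. For this $g$, the original coefficients satisfy $|Y_\beta-Y_{\beta'}|\leq2c_1r$. There are only finitely many $g$, so we may let $r\arr0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The conjecture of Bloch}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $K$ be a finite product of number fields. By Dirichlet's unit theorem, every homomorphism $K^\times\arr\R$ has the form
\begin{equation}\label{expand}
z\mapsto\sum_{\fp}c_\fp\,{\rm ord}_\fp(z)+\sum_{\iota:K\arr\C}c_\iota\log|\iota z|,\qquad c_{\bar\iota}=c_\iota .
\end{equation}
By the product formula we can arrange that $\sum c_\iota=0$. We can now prove the main theorem.

\begin{thm}\label{main}
Let $C$ be a smooth projective geometrically connected curve over a number field $k$. Then $V(C)$ is a torsion group. Equivalently, the complex
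\[
K_2(k(C))\overset{\partial}{\larr}\bigoplus_{x\in C}k(x)^\times\overset{N}{\larr}k^\times\arr 0
\]
is exact modulo torsion.
\end{thm}
\begin{proof}
Suppose not. By Lemma \ref{overQ} and Proposition \ref{reduction}, we may assume that $k=\q$, that $\eps$ and $s$ are as in that proposition, and that $\{P_\infty,\eps\}$ has infinite order. Its norm is $\pm1$, while the norm of $\{P_\infty,c\}$ is $c^n$ for $c\in\q^\times$. So there is a homomorphism $\phi:SK_1(C)\arr\R$ such that
\[
\phi\{P_\infty,\eps\}=1,\qquad \phi\{P_\infty,c\}=0\quad\text{for all } c\in\q^\times .
\]
Since $P_f$ is linearly equivalent to $P_\infty$, we also have $\phi\{P_f,c\}=0$. The generic fibres of $P_f$, $P_g$ and $P_\infty$ are reduced and disjoint. Hence the tame symbol of $f/S_1$ and $g/S_1^d$ gives
\begin{equation}\label{weil}
\phi\{P_f,g[f]\}=\phi\{P_g,f/S_1\}+\phi\{P_\infty,g/S_0^d\}.
\end{equation}

For good $f$, write $\phi\{P_f,\cdot\}$ in the form (\ref{expand}) with $\sum c_\iota=0$, and let $X(f,x)$ be the coefficient of the split point $x$. Since $\phi\{P_f,p\}=0$, the function $X(f,\cdot)$ is balanced. By (\ref{smooth}), on the support of $\mu$ the left side of (\ref{weil}) is $\sum X(f,x_i)+\Psi_f(\gamma)$, where $\Psi_f\in\EE_\alpha$ has the coefficients $c_\iota$.

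Write $\phi\{P_g,\cdot\}$ in the form (\ref{expand}) too. Let $Y(g,x)$ be the coefficient of $x$ if $P_g$ is regular and horizontal at $x$, and zero otherwise. On the support of $\mu$, the scheme $P_f\cap P_g$ consists of the reduced points $x_1,\dots,x_u$, over distinct primes. So $P_g$ contains none of the fibres over these primes, it is regular at each $x_i$, and $f$ is a uniformizer there. The section $f$ has no other zero on $P_g$, and the zeros of $S_1$ on $P_g$ depend only on $g$. Hence the right side of (\ref{weil}) is $\sum Y(g,x_i)+\Psi_g(\alpha)$, where the coefficients $Y_\beta$ of $\Psi_g\in\EE_\gamma$ are the archimedean coefficients of $\phi\{P_g,\cdot\}$.

Thus we have a solution of (\ref{rec}) for each large $H$. By Proposition \ref{rigid} there is a $g$ for which these archimedean coefficients are all equal. Then $\phi\{P_g,\cdot\}$ vanishes on algebraic units. By Lemma \ref{units},
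\[
0=\phi\{P_g,\eps\}=d\,\phi\{P_\infty,\eps\}=d,
\]
which is a contradiction.
\end{proof}

For a smooth projective variety $X$, let $SK_1(X)=CH^{\dim X+1}(X,1)$ be the quotient of $\bigoplus_xk(x)^\times$, where $x$ runs over the closed points, by the tame symbols from all integral subschemes of dimension one.

\begin{cor}\label{cor}
{\rm (i)} If $X$ is a smooth projective geometrically connected variety over a number field $k$, then the norm induces an isomorphism $SK_1(X)\otimes\q\simeq k^\times\otimes\q$.
\par {\rm (ii)} If $\Spec A$ is a smooth affine curve over a number field, then $SK_1(A)$ is torsion.
\par {\rm (iii)} If $\Spec A$ is a smooth affine curve over $\overline\q$, then $SK_1(A)=0$, and $\SL_m(A)$ is generated by elementary matrices for all $m\geq3$.
\end{cor}
\begin{proof}
(i) The cokernel of the norm is killed by the degree of any closed point. If $\dim X\geq 1$, Bertini's theorem shows that any finite set of closed points lies on a smooth geometrically connected curve in $X$. So the kernel is torsion by Theorem \ref{main}.

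(ii) We may assume that $A$ is a domain with field of constants $k$. By the localization sequence, $SK_1(A)$ is the quotient of $SK_1(C)$ by the groups $k(x)^\times$ of the points at infinity of the compactification $C$. The norms from one such point form a subgroup of $k^\times$ with torsion quotient. Now apply Theorem \ref{main}.

(iii) The group $SK_1(A)$ is torsion, by (ii) and passage to the limit. We may assume that $A$ is a domain, with fraction field $F$. By the theorems of Tsen and Merkurjev-Suslin \cite{ms}, $K_2(F)$ is divisible. So its image in $\bigoplus_x\overline\q^\times$ is a direct summand, and the torsion of the cokernel is generated by the symbols $\{x,\zeta\}$ with $\zeta$ a root of unity. Hence $SK_1(A)$ is a quotient of $\Pic(A)\otimes\mu(\overline\q)$, which is zero because $\Pic(A)$ is divisible. The last claim follows from the stability theorem for Dedekind rings \cite{bms}.
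\end{proof}

\begin{thebibliography}{99}

\bibitem{bms} H. Bass, J. Milnor, J.-P. Serre. Solution of the congruence subgroup problem for $\SL_n$ ($n\geq3$) and ${\rm Sp}_{2n}$ ($n\geq2$). Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem{beilinson} A. A. Beilinson. Higher regulators and values of $L$-functions. J. Soviet Math. 30 (1985), 2036--2070.

\bibitem{bloch} S. Bloch. Algebraic $K$-theory and classfield theory for arithmetic surfaces. Ann. of Math. 114 (1981), 229--265.

\bibitem{blr} M. Blum, M. Luby, R. Rubinfeld. Self-testing/correcting with applications to numerical problems. J. Comput. System Sci. 47 (1993), 549--595.

\bibitem{cohen} S. D. Cohen. The distribution of Galois groups and Hilbert's irreducibility theorem. Proc. London Math. Soc. 43 (1981), 227--250.

\bibitem{dk} W. Duke, E. Kowalski. A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations. Invent. Math. 139 (2000), 1--39.

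\bibitem{garland1} H. Garland. A finiteness theorem for $K_2$ of a number field. Ann. of Math. 94 (1971), 534--548.

\bibitem{garland2} H. Garland. $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups. Ann. of Math. 97 (1973), 375--423.

\bibitem{gt} B. Green, T. Tao. The primes contain arbitrarily long arithmetic progressions. Ann. of Math. 167 (2008), 481--547.

\bibitem{hs} T. Hiranouchi, R. Sugiyama. Divisibility and torsion in higher Chow groups over arithmetic fields. arXiv:2609.11178.

\bibitem{hutchinson} K. Hutchinson. A Bloch-Wigner complex for $\SL_2$. J. K-Theory 12 (2013), 15--68.

\bibitem{ik} H. Iwaniec, E. Kowalski. Analytic Number Theory. AMS Colloquium Publications 53, 2004.

\bibitem{ks} K. Kato, S. Saito. Unramified class field theory of arithmetical surfaces. Ann. of Math. 118 (1983), 241--275.

\bibitem{nfs} A. K. Lenstra, H. W. Lenstra (eds.). The Development of the Number Field Sieve. Lecture Notes in Math. 1554, Springer, 1993.

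\bibitem{ms} A. S. Merkurjev, A. A. Suslin. $K$-cohomology of Severi-Brauer varieties and the norm residue homomorphism. Math. USSR Izv. 21 (1983), 307--340.

\bibitem{mt} B. Mirzaii, E. Torres P\'erez. A refined Bloch-Wigner exact sequence in characteristic 2. arXiv preprint, April 2023.

\bibitem{mb} L. Moret-Bailly. Groupes de Picard et probl\`emes de Skolem II. Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 181--194.

\bibitem{raskind} W. Raskind. On $K_1$ of curves over global fields. Math. Ann. 288 (1990), 179--193.

\bibitem{scholl} A. J. Scholl. Classical motives. Proc. Sympos. Pure Math. 55, Part 1 (1994), 163--187.

\bibitem{suslin} A. A. Suslin. $K_3$ of a field and the Bloch group. Proc. Steklov Inst. Math. 183 (1991), 217--239.

\end{thebibliography}

\end{document}
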